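# Repelling periodic points, entropy and rigidity of uniformly quasiregular maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that repelling periodic points are dense in the Julia set of every non-injective uniformly quasiregular map of a closed manifold or of $\mathbb R^n$. On a closed manifold, we prove that the topological entropy is the logarithm of the degree. In dimension $n\ge3$, either the map is a Lattès map or its equilibrium measure has dimension less than $n$. This proves Kangasniemi's conjecture that only rational homology spheres carry non-Lattès maps. It also determines which simply connected 4-manifolds carry uniformly quasiregular dynamics.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented, smooth Riemannian $n$-manifold, $n\ge2$. A continuous map $g\in W^{1,n}_{\rm loc}$ is *$K$-quasiregular* if $|Dg|^n\le KJ_g$ almost everywhere. Its *branch set* $B_g$ is the set where it is not a local homeomorphism. A non-constant self-map $f$ is *uniformly quasiregular* (uqr) if all its iterates are $K$-quasiregular for one $K$. The Julia set $\mathcal J(f)$ is the set where the iterates are not normal.

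A fixed point of $f^m$ is *repelling* if it has an open neighbourhood $N$ such that $f^m|_N$ is injective and $N\Subset f^m(N)$. This agrees with the definition by generalized derivatives, and repelling points lie in $\mathcal J(f)$ [HMM, §4].

### Repelling points

Fatou and Julia proved that the Julia set of a rational map is the closure of its repelling periodic points. Whether this holds for uqr maps has been open; see Fletcher and Stoertz [FS]. Siebert [S] showed that $\mathcal J(f)$ lies in the closure of all periodic points. Density of the repelling ones was known for $n\geq3$ under additional hypotheses:

- the Fatou set in $S^n$ is empty or disconnected (Hinkkanen, Martin and Mayer [HMM]);
- $\mathcal J(f)$ is not contained in the closure of the forward orbit of $B_f$ (Siebert [S]);
- refinements of these conditions on closed manifolds (Okuyama and Pankka [OP2]);
- $f$ is of polynomial type and $\mathcal J(f)$ is a Cantor set (Fletcher [F] for tame Cantor sets, [FS] in general).

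**Theorem A.** *Let $f$ be a non-injective uqr self-map of $M$ or of $\mathbb R^n$. Then $\mathcal J(f)$ is the closure of the set of repelling periodic points of $f$.*

In particular, the Poincaré linearizers studied in [HMM, F, FS] exist for every non-injective uqr map of $\mathbb R^n$ or $S^n$.

### Entropy and equidistribution

Let $f:M\to M$ be uqr of degree $d\ge2$, and normalize $\operatorname{vol}M=1$. Okuyama and Pankka [OP1] constructed the *equilibrium measure* $\mu=\lim d^{-m}(f^m)^*\mathrm{vol}$. They proved that it is mixing and has support $\mathcal J(f)$.

Kangasniemi, Okuyama, Pankka and Sahlsten [KOPS] proved $h_{\rm top}(f)=\log d$ when $M$ is not a rational homology sphere. They left the remaining case, which includes $S^n$, as an open question.

**Theorem B.** *Let $f:M\to M$ be uqr of degree $d\ge 2$. Then:*

1. *$\mu(B_f)=0$.*
2. *$h_{\rm top}(f)=h_\mu(f)=\log d$.*
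3. *There are finite sets $P_m$ of repelling fixed points of $f^m$ such that $d^{-m}\sum_{p\in P_m}\delta_p\to\mu$ weakly.*

For rational maps see Lyubich [L]. As explained in [KOPS], part 2 gives Shub's entropy conjecture for these maps.

### Rigidity

We call $f$ a *Lattès map* if there are

- a discrete cocompact group $\Gamma$ of orientation-preserving isometries of $\mathbb R^n$,
- a quasiregular map $\Theta:\mathbb R^n\to M$ inducing a homeomorphism $\mathbb R^n/\Gamma\to M$, and
- an expanding similarity $A$ with $A\Gamma A^{-1}\subset\Gamma$ and $f\circ\Theta=\Theta\circ A$.

Martin and Mayer [MM] proved that a uqr map of $S^n$, $n\ge3$, is of Lattès type if its conical points have positive volume. Kangasniemi [K1, Theorem 1.2] proved that $\mu$ is absolutely continuous if $M$ is not a rational homology sphere. He conjectured that $f$ is then of Lattès type; see also [KOPS, §1].

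**Theorem C.** *Let $n\ge3$ and let $f:M\to M$ be uqr of degree at least 2. Either $f$ is a Lattès map and $\mu$ is equivalent to volume, or $\mu$ is carried by a Borel set of Hausdorff dimension less than $n$.*

*In particular, if $M$ is not a rational homology sphere, then $f$ is a Lattès map, and $M$ is homeomorphic to the quotient of a torus by a finite group.*

The first assertion is the higher-dimensional form of Zdunik's theorem [Z]. The second is Kangasniemi's conjecture, which is classical for $n=2$.

**Corollary D.** *Up to homeomorphism, the closed simply connected 4-manifolds admitting a uqr map of degree at least 2 are exactly $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$.*

Kangasniemi [K2] had excluded $(S^2\times S^2)\#(S^2\times S^2)$. The longer list of simply connected 4-manifolds receiving a quasiregular map from $\mathbb R^4$ is given by Heikkilä and Pankka [HP].

### Method

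The classical construction of inverse branches counts critical values. This fails for $n\ge3$, where the branch set is neither finite nor algebraic. We make no estimate on the branch set.

Instead, we show that a ball on which $\mu$ is doubling is expanded to definite size, with bounded degree, by a suitable iterate. Every finite measure on a manifold is doubling at a definite proportion of scales around almost every point. Ergodicity then turns bounded degree into injectivity.

We do not prove uniqueness of the measure of maximal entropy. Nor do we settle the conjecture of [MM] on Julia sets of positive volume in $S^n$.

## 2. Standard facts

We use the following properties of non-constant $K$-quasiregular maps; see [R].

**(Q1)** They are open and discrete, and they satisfy the area formula. Images and preimages of null sets are null. The branch set is closed, is null, and does not disconnect any domain. Local inverses are $K^{n-1}$-quasiregular. The Jacobian is locally in $L^p$ for some $p>1$.

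**(Q2)** The local index $i(x,g)\ge1$ is multiplicative, and it exceeds 1 exactly on $B_g$. Suppose $g$ is proper onto a domain. Then $\sum_{g(x)=y}i(x,g)$ is a constant, the degree, which equals the maximal cardinality of a fibre. The function
$$g_*\psi(y)=\sum_{g(x)=y}i(x,g)\psi(x)$$
is continuous if $\psi$ is continuous, and lies in $W^{1,n}_{\rm loc}$ if $\psi$ is smooth [HKM, Lemmas 14.30–14.31].

**(Q3)** A locally uniform limit $g$ of $K$-quasiregular maps $g_k$ on a domain is $K$-quasiregular.

- If $g$ is constant, then $J_{g_k}\to0$ in $L^1_{\rm loc}$, by Caccioppoli's inequality.
- If $g$ is non-constant, each value of $g$ has a neighbourhood covered by all $g_k$ with $k$ large.
- If $g$ is injective near a closed ball $\overline Z$, then $g_k|_Z$ is eventually injective, and $(g_k|_Z)^{-1}\to(g|_Z)^{-1}$ locally uniformly on $g(Z)$.

The last two statements follow from the stability of the topological degree.

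**(Q4)** Bounded families of $K$-quasiregular maps into $\mathbb R^n$ are normal. So are families of $K$-quasiregular maps into $M$ that omit a fixed infinite set, by Rickman's Montel theorem (see [OP1, §6]).

## 3. Comparing mass and energy

To include transcendental maps, we work in Sections 3–5 with a proper map $f:U\to V$ of degree $d\ge2$ of one of two kinds.

- **(I)** $U=V=M$ and $f$ is uqr.
- **(II)** $V$ is a Euclidean ball, $U\Subset V$ is open, and $f$ is the restriction of a uqr map of $\mathbb R^n$.

Rescale so that $\operatorname{vol}V=1$. Let $U_m$ be the domain of $f^m$, with $U_0=V$. Then $f^m:U_m\to V$ is proper of degree $d^m$, and $U_{m+1}\Subset U_m$. Put
$$L=d^{-1}f_*,\qquad \mu_m=d^{-m}J_{f^m}\mathbf 1_{U_m}\,\mathrm{vol}.$$
By the area formula, $\int\psi\,d\mu_m=\int_V L^m\psi\,d\mathrm{vol}$.

**Proposition 3.1.** *The measures $\mu_m$ converge weakly to a probability measure $\mu$ on $\bigcap U_m$, which is invariant, mixing and non-atomic. There is a constant $C$ such that, for all $m\ge0$ and all bounded continuous $\varphi\ge0$ in $W^{1,n}(V)$,*
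$$\left|\Big(d^m\!\int\varphi^n\,d\mu\Big)^{1/n}-\Big(\int_{U_m}\varphi^nJ_{f^m}\Big)^{1/n}\right|\le C\|\nabla\varphi\|_n .\tag{1}$$

In case (I), $\mu$ is the measure of [OP1], and only (1) is new.

*Proof.* First let $\varphi$ be smooth and positive on $\overline V$, and set $v_m=(L^m\varphi^n)^{1/n}$. This function is bounded, continuous and in $W^{1,n}_{\rm loc}(V)$.

Near any point outside the relatively closed null set $f^m(B_{f^m})$, we have $v_m^n=d^{-m}\sum_j(\varphi\circ\beta_j)^n$, where the $\beta_j$ are the local inverses of $f^m$. Hölder's inequality gives
$$|\nabla v_m|^n\le d^{-m}\sum_j|\nabla(\varphi\circ\beta_j)|^n\le K^{n-1}d^{-m}\sum_j\big(|\nabla\varphi|^n\circ\beta_j\big)J_{\beta_j}.$$
Hence $\|\nabla v_m\|_n\le Cd^{-m/n}\|\nabla\varphi\|_n$.

Let $c_m=\int_Vv_m\,d\mathrm{vol}$. The Sobolev–Poincaré inequality bounds $\|v_m-c_m\|_q$ by $C_q\|\nabla v_m\|_n$ for every $q<\infty$. Since $\mu_1$ has a density in $L^p$ for some $p>1$, we get
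$$\|v_m-c_m\|_{L^n(\mu_0)}+\|v_m-c_m\|_{L^n(\mu_1)}\le Cd^{-m/n}\|\nabla\varphi\|_n .$$
But $\|v_m\|_{L^n(\mu_j)}=\|\varphi\|_{L^n(\mu_{m+j})}$. Therefore
$$\big|\,\|\varphi\|_{L^n(\mu_{m+1})}-\|\varphi\|_{L^n(\mu_m)}\big|\le Cd^{-m/n}\|\nabla\varphi\|_n .$$
Every positive smooth function has the form $\varphi^n$, so $\mu_m$ converges weakly. Summing the geometric series gives (1). Approximation extends (1) to the stated class of $\varphi$.

Take $m=0$ in (1), with $\varphi$ equal to 1 at a given point and of arbitrarily small $W^{1,n}$-norm. This shows that $\mu$ has no atoms.

Passing to the limit in $\int L\psi\,d\mu_m=\int\psi\,d\mu_{m+1}$ gives $\int L\psi\,d\mu=\int\psi\,d\mu$. Thus, for Borel sets $E$,
$$d^m\mu(E)=\int\sum_{x\in E\cap f^{-m}(y)}i(x,f^m)\,d\mu(y).\tag{2}$$
In particular, $\mu$ is invariant.

Finally, the case $m=0$ of (1), applied to $|v_k-c_k|$, shows that $v_k-c_k\to0$ in $L^n(\mu)$. The $v_k$ are uniformly bounded and $\int v_k^n\,d\mu=\int\varphi^n\,d\mu$. So for every smooth $\psi$,
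$$L^k\psi\to\int\psi\,d\mu\quad\text{in }L^1(\mu)\text{ and in }L^1(\mathrm{vol}).\tag{3}$$
Since $\int(\chi\circ f^k)\psi\,d\mu=\int\chi\,L^k\psi\,d\mu$, this proves mixing. ∎

Let $X=\operatorname{supp}\mu$. By (2), $f^{-1}(X)=X=f(X)$. In case (I), $X=\mathcal J(f)$ by [OP1, Theorem 2].

## 4. Doubling scales

Fix $r_0>0$ so small that, for every $x\in X$, we have $B(x,r_0)\Subset V$ and normal coordinates on this ball are 2-bi-Lipschitz. Write $\mathbb B_t=\{z\in\mathbb R^n:|z|<t\}$. Put $e_{x,r}(z)=\exp_x(rz)$, using an oriented orthonormal frame at $x$.

**Lemma 4.1.** *There are $\varepsilon,\theta\in(0,1)$ with the following property. If $x\in X$, $r\le r_0$ and $d^m\mu(B(x,r))\le\varepsilon$, then*
$$B(x,\theta r)\subset U_m\quad\text{and}\quad f^m(B(x,\theta r))\subset B(f^m(x),r_0/2).$$

*Proof.* Put $\eta=r_0/2$ and $y=f^m(x)$. For $s\in(0,1)$, apply (1) to the logarithmic cutoff that equals 1 on $B(x,sr)$ and vanishes outside $B(x,r)$. This gives
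$$\mathcal E:=\int_{B(x,sr)\cap U_m}J_{f^m}\le\Big(\varepsilon^{1/n}+C\big(\log\tfrac1s\big)^{(1-n)/n}\Big)^n.$$
So we can make $\mathcal E$ as small as we like, uniformly in $x,r,m$, by choosing $s$ and $\varepsilon$.

Define $u=\min\{\operatorname{dist}(f^m(\cdot),y),\eta\}$ on $U_m$, and $u=\eta$ elsewhere. By properness, $u=\eta$ outside a compact subset of $U_m$. So $u$ is a continuous Sobolev function, and $\int_{B(x,sr)}|\nabla u|^n\le K\mathcal E$. By Fubini's theorem and Morrey's inequality on $(n-1)$-spheres, there is $t\in(sr/2,sr)$ such that the oscillation of $u$ on $S=\partial B(x,t)$ is at most $C\mathcal E^{1/n}$.

Choose $s$ and $\varepsilon$ so that this oscillation is less than $\eta/4$, and so that $\mathcal E$ is less than the volumes of the two domains
$$\Omega_1=B(y,\eta/4),\qquad \Omega_2=\{w:\eta/2<\operatorname{dist}(w,y)<\eta\}.$$
Each component of $f^{-m}(\Omega_j)$ maps onto $\Omega_j$. By the area formula, no such component is contained in $B(x,t)$.

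The component of $f^{-m}(\Omega_1)$ through $x$ therefore meets $S$, so $u<\eta/2$ on $S$. It follows that $f^{-m}(\Omega_2)$ misses $S$, and hence misses $B(x,t)$. Since $u$ is continuous and $u(x)=0$, we get $u\le\eta/2$ on $B(x,t)$. Take $\theta=s/2$. ∎

Put $b=4/\theta$. Since $\mu$ has no atoms, there is $r_1\le r_0/b$ with $\mu(B(x,br_1))\le\varepsilon$ for all $x\in X$. For $x\in X$ and $0<r\le r_1$, define the integer $m(x,r)\ge0$ by
$$\varepsilon/d<d^{\,m(x,r)}\mu(B(x,br))\le\varepsilon .\tag{4}$$
By Lemma 4.1 and (Q4), the maps
$$g_{x,r}=f^{m(x,r)}\circ e_{x,r}:\mathbb B_4\to V$$
are well defined and form a normal family.

Call the pair $(x,r)$ *$\Delta$-doubling* if $\mu(B(x,br))\le\Delta\,\mu(B(x,r))$.

**Lemma 4.2.**

(a) *For fixed $\Delta$, every limit of maps $g_{x,r}$ along $\Delta$-doubling pairs is non-constant.*

(b) *There is an integer $\ell\geq1$ such that $m(x,b^{-\ell}r)\ge m(x,r)+1$ for all $x\in X$ and $r\le r_1$.*

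*Proof.* Let $g_k=g_{x_k,r_k}$, $m_k=m(x_k,r_k)$ and $0<s_k\le1$. We claim that if $g_k(s_k\,\cdot)$ converges locally uniformly to a constant, then
$$\frac{\mu(B(x_k,s_kr_k))}{\mu(B(x_k,br_k))}\to0.\tag{5}$$

The constant lies in $X$. So for each fixed $j$, the maps $f^j\circ g_k(s_k\,\cdot)$ are eventually defined on $\mathbb B_3$ and tend to a constant. By (Q3),
$$\int_{B(x_k,2s_kr_k)}J_{f^{m_k+j}}\to0.$$
Apply (1) to a cutoff that equals 1 on $B(x_k,s_kr_k)$ and vanishes outside the double ball. Its gradient has bounded $L^n$-norm, so
$$\limsup_k d^{\,m_k+j}\mu(B(x_k,s_kr_k))\le C,$$
with $C$ independent of $j$. Letting $j\to\infty$ and using (4) proves (5).

Taking $s_k=1$ gives (a).

If $s_k\to0$, then by normality a subsequence of $g_k(s_k\,\cdot)$ tends to a constant. Hence, by (5), there is $s>0$ with $\mu(B(x,sr))\le\mu(B(x,br))/d$ for all $x\in X$ and $r\le r_1$. Any $\ell$ with $b^{1-\ell}\le s$ satisfies (b). ∎

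For $x\in X$ and $\delta<r_0$, let $W_m(x,\delta)$ be the component of $f^{-m}(B(f^m(x),\delta))$ containing $x$. Let $D_m(x,\delta)$ be the degree of $f^m$ on this component.

The function $D_m(\cdot,\delta)$ is lower semicontinuous. Indeed, finitely many points of a fibre in $W_m(x,\delta)$, together with a neighbourhood of $x$, lie in a compact connected subset of $W_m(x,\delta)$. That subset lies in $W_m(x',\delta)$ for all $x'$ near $x$.

The map $f:W_{m+1}(x,\delta)\to W_m(f(x),\delta)$ is proper, and degrees multiply. Hence
$$D_{m+1}(x,\delta)\ge D_m(f(x),\delta),\tag{6}$$
with equality exactly when $f$ is injective on $W_{m+1}(x,\delta)$.

**Lemma 4.3.** *For each $\Delta$ there are $\delta>0$ and $D$ such that $D_{m(x,r)}(x,\delta)\le D$ for every $\Delta$-doubling pair $(x,r)$.*

*Proof.* Otherwise there are $\Delta$-doubling pairs $(x_k,r_k)$ with $D_{m_k}(x_k,1/k)>k$, where $m_k=m(x_k,r_k)$. By Lemma 4.2(a), we may assume that $g_k=g_{x_k,r_k}$ converges to a non-constant map $g$.

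Since $g$ is discrete, there is $t\in(0,1)$ with $g(0)\notin g(\partial\mathbb B_t)$. For large $k$, the set $g_k(\partial\mathbb B_t)$ misses $B(g_k(0),1/k)$. Thus $W_{m_k}(x_k,1/k)\subset B(x_k,tr_k)$. Counting preimages of $g_k(0)$ with their indices gives, for large $k$,
$$D_{m_k}(x_k,1/k)\le\deg(g_k,\mathbb B_t,g_k(0))=\deg(g,\mathbb B_t,g(0)).$$
This is a contradiction. ∎

**Proposition 4.4.** *There are $\delta,c>0$ and $D$ such that, for $\mu$-almost every $x$, the set $\{m:D_m(x,\delta)\le D\}$ has lower density at least $c$.*

*Proof.* Take $\delta$ and $D$ from Lemma 4.3 with $\Delta=b^{3n}$. By differentiation of volume with respect to $\mu$, for $\mu$-almost every $x$ we have $\liminf_{r\to0}r^{-n}\mu(B(x,r))>0$. Fix such an $x$. Put $a_k=\mu(B(x,b^{-k}r_1))$, so that $a_k\ge c_xb^{-nk}$ for some $c_x>0$.

The ratios $a_{k-1}/a_k$, $1\le k\le N$, are at least 1, and their product is at most $b^{nN}/c_x$. So at most $N/3+O(1)$ of them exceed $\Delta$. For large $N$, at least $N/2$ of the pairs $(x,b^{-k}r_1)$, $1\le k\le N$, are therefore $\Delta$-doubling.

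The sequence $m_k=m(x,b^{-k}r_1)$ is non-decreasing. By Lemma 4.2(b), it takes each value at most $\ell$ times. Fix an integer $\kappa>n\log b/\log d$. By (4), $d^{m_N}\le1/a_{N-1}$, so $m_N<\kappa N$ for large $N$.

Thus at least $N/(2\ell)$ integers $m<\kappa N$ satisfy $D_m(x,\delta)\le D$. Take $c=1/(2\ell\kappa)$. ∎

## 5. Inverse branches and periodic points

Let $\hat X$ be the space of backward orbits $\hat x=(x_0,x_1,\dots)$ in $X$, where $f(x_{j+1})=x_j$. Let $\hat\mu$ be the natural extension of $\mu$. Each coordinate has law $\mu$, and $\hat\mu$ is invariant and mixing for the shift. Define the closed sets
$$R_\rho=\{\hat x: D_m(x_m,\rho)=1\text{ for all }m\}.$$
They increase as $\rho$ decreases.

**Theorem 5.1.** *We have $\mu(B_f)=0$, and $\hat\mu(R_\rho)\to1$ as $\rho\to0$.*

*Proof.* By Proposition 4.4, for almost every $x$ there are infinitely many $m$ with
$$\prod_{j<m}i(f^j(x),f)=i(x,f^m)\le D.$$
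So almost every orbit visits $B_f$ only finitely often. Poincaré recurrence gives $\mu(B_f)=0$.

Let $Y_m=\{\hat x:D_m(x_m,\delta)\le D\}$. These sets decrease, by (6). By Proposition 4.4 and Fatou's lemma,
$$\liminf_{N\to\infty}\frac1N\sum_{m<N}\hat\mu(Y_m)\ge c.$$
Hence $\hat\mu(\bigcap Y_m)\ge c$.

Take $\hat x\in\bigcap Y_m$ with no coordinate in $B_f$. The degrees $D_m(x_m,\delta)$ are non-decreasing and bounded, so they are constant from some $m_0$ on. Thus $f$ is injective on $W_m(x_m,\delta)$ for every $m>m_0$. Also, $f^{m_0}$ is a local homeomorphism at $x_{m_0}$, so $D_{m_0}(x_{m_0},\rho)=1$ for some $\rho\le\delta$. It follows that $\hat x\in R_\rho$.

So $R=\bigcup_\rho R_\rho$ has positive measure. If $(x_0,x_1,\dots)\in R_\rho$, then $(x_1,x_2,\dots)\in R$, because $W_1(x_1,\rho)$ contains a ball about $x_1$. By ergodicity, $\hat\mu(R)=1$. ∎

An *inverse branch of order $m$* on a ball $B\subset V$ is a continuous map $\beta:B\to U_m$ with $f^m\circ\beta=\mathrm{id}$. It is a $K^{n-1}$-quasiconformal map onto an open set. By (2),
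$$\mu(\beta(E))=d^{-m}\mu(E)\quad\text{for Borel }E\subset B.\tag{7}$$
Two branches of the same order that agree at one point agree on all of $B$.

**Lemma 5.2.** *Let $B=B(y,\rho)$, with $y\in X$ and $\rho<r_0$, and let $E\subset B$ be compact. Then $\operatorname{diam}\beta(E)\to0$ as $m\to\infty$, uniformly over inverse branches $\beta$ of order $m$ on $B$.*

*Proof.* Take any sequence of branches $\beta_k$ whose orders tend to infinity. By (7), after passing to a subsequence, $\sum_k\mu(\beta_k(B))<1$. The $\beta_k$ then omit a common set of positive $\mu$-measure, which is infinite. By (Q4), a further subsequence converges to a map $\beta$, and $\beta(y)\in X$.

If $\beta$ were non-constant, the sets $\beta_k(B)$ would eventually contain a fixed neighbourhood of $\beta(y)$. This contradicts $\mu(\beta_k(B))\to0$. So $\beta$ is constant, which proves the lemma. ∎

We now use the closing argument of Briend and Duval [BD]. Let $\mathrm{Rep}_m$ be the set of repelling fixed points $p\in X$ of $f^m$ such that the iterates of the local inverse of $f^m$ converge to $p$ uniformly near $p$.

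**Theorem 5.3.** *For every open set $O\subset V$,*
$$\liminf_{m\to\infty}d^{-m}\,\#(\mathrm{Rep}_m\cap O)\ge\mu(O).$$

*Proof.* Fix $\tau>0$, and choose $\rho<r_0$ with $\hat\mu(R_\rho)>1-\tau$. Choose finitely many disjoint compact sets $E_i\subset O\cap X$, each of positive measure and of diameter less than $\rho/8$, with $\sum\mu(E_i)>\mu(O)-\tau$. Choose $\eta\in(0,\rho/8)$ so that their $\eta$-neighbourhoods are disjoint and contained in $O$. Pick $y_i\in E_i$, and put $B_i=B(y_i,\rho/2)$ and $B_i'=B(y_i,\rho/4)$.

Let $H_{i,m}$ be the set of inverse branches $\beta$ of order $m$ on $B_i$ with $\beta(E_i)\cap E_i\ne\emptyset$. If $\hat x\in R_\rho$ and $x_0,x_m\in E_i$, then $x_m\in\beta(E_i)$ for some $\beta\in H_{i,m}$. By (7) and mixing,
$$\#H_{i,m}\,d^{-m}\mu(E_i)\ \ge\ \hat\mu\{\hat x\in R_\rho:x_0,x_m\in E_i\}\ \longrightarrow\ \hat\mu\{\hat x\in R_\rho:x_0\in E_i\}\,\mu(E_i).$$
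Hence $\liminf_m d^{-m}\sum_i\#H_{i,m}\ge\mu(O)-2\tau$.

For large $m$, Lemma 5.2 shows that each $\beta\in H_{i,m}$ maps $\overline{B_i'}$ into the $\eta$-neighbourhood of $E_i$, which lies in $B_i'$. By Brouwer's theorem, $\beta$ has a fixed point $p$ in that neighbourhood. It is repelling, since $f^m$ maps $\beta(B_i')\Subset B_i'$ homeomorphically onto $B_i'$.

The iterates $\beta^k$ are inverse branches on $B_i'$. By Lemma 5.2, they converge to $p$ locally uniformly. In particular $p=\lim\beta^k(y_i)\in X$, so $p\in\mathrm{Rep}_m\cap O$.

Different pairs $(i,\beta)$ give different points $p$. Let $\tau\to0$. ∎

**Proof of Theorem B.** Part 1 is contained in Theorem 5.1.

Theorem 1.3 of [KOPS] states that if a probability measure satisfies (2) and gives no mass to $B_f$, then its entropy and the topological entropy both equal $\log d$. This gives part 2.

For part 3, take finitely many disjoint open sets $O_i$ of small diameter and total measure 1. By Theorem 5.3, we can select $(\mu(O_i)+o(1))d^m$ points of $\mathrm{Rep}_m$ in each $O_i$. Let the diameters tend to zero and diagonalize. ∎

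**Proof of Theorem A.** For self-maps of $M$, apply Theorem 5.3 with $X=\mathcal J(f)$. A uqr map of $\mathbb R^n$ without an essential singularity at $\infty$ extends to $S^n$, so it is covered too.

Now suppose that $f:\mathbb R^n\to\mathbb R^n$ has an essential singularity at $\infty$. Let $O$ be an open set meeting $\mathcal J(f)$. It suffices to find a ball $V$, a domain $U\Subset V$ contained in $O$, and $m\ge1$ such that $f^m:U\to V$ is proper. If the degree is 1, Brouwer's theorem applied to the inverse gives a repelling fixed point in $U$. Otherwise, apply Theorem 5.3 in case (II).

*Suppose $\mathcal J(f)$ is infinite.* By [OP2, Theorem 1], only finitely many points have finite backward orbit, and $\mathcal J(f)$ has no isolated points. Choose $x\in O\cap\mathcal J(f)$ with infinite backward orbit.

The Miniowitz–Zalcman lemma (see [OP2, §2]) gives $x_k\to x$, $\rho_k\to0$ and $m_k\ge1$ such that $f^{m_k}(x_k+\rho_kz)$ converges locally uniformly on $\mathbb R^n$ to a non-constant quasiregular map $g$. By (Q3), $g$ omits $\infty$. By Rickman's Picard theorem, it omits only finitely many values. After composing with a fixed iterate of $f$, we may therefore assume that $g(z_0)=x$ for some $z_0$.

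Choose a ball $Z$ about $z_0$ and a ball $V\subset O$ about $x$ with $g(\partial Z)\cap\overline V=\emptyset$. For large $k$, the component $U$ of $f^{-m_k}(V)$ containing $x_k+\rho_kz_0$ lies in $x_k+\rho_kZ\Subset V$, as required.

*Suppose $\mathcal J(f)$ is finite.* Choose a ball $Z\Subset O$ about a point $x\in\mathcal J(f)$, with $\partial Z$ in the Fatou set. By the maximum principle and (Q4), the iterates are unbounded on $\partial Z$. By normality and (Q3), a subsequence tends to $\infty$ uniformly on $\partial Z$.

Let $V$ be a ball containing $\overline Z\cup\mathcal J(f)$. For large $m$ in this subsequence, the component $U$ of $f^{-m}(V)$ containing $x$ lies in $Z$, as required. ∎

## 6. Rigidity: proof of Theorem C

We are now in case (I), with $n\ge3$.

Suppose first that $f$ is a Lattès map, and let $\lambda$ be the ratio of $A$. Let $\nu$ be the image under $\Theta$ of normalized Lebesgue measure on a fundamental domain. Then $\nu$ is equivalent to volume, and $\nu(f(E))=\lambda^n\nu(E)$ whenever $f|_E$ is injective. Comparing total masses gives $\lambda^n=d$, so $\int L\psi\,d\nu=\int\psi\,d\nu$. By (3) and bounded convergence, $\nu=\mu$.

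From now on, assume that **$\mu$ is not carried by a Borel set of dimension less than $n$**. By [K1, Theorem 1.2], this holds whenever $M$ is not a rational homology sphere. We show that $f$ is a Lattès map.

Step 1 uses a square-root sum of the kind used by Bourgain [B]. Steps 2–4 follow the blow-up strategy of Tukia and of Martin and Mayer [MM].

### Step 1. On some non-empty open set $W$, the measure $\mu$ is equivalent to volume.

Cover $M$ by finitely many images of $[0,1)^n$ under smooth charts defined near the closed cube. In each chart, write $\nu$ for the measure corresponding to $\mu$. For a dyadic cube $Q$ with $\nu(Q)>0$, put
$$H_l(Q)=\sum_{Q'}\Big(\frac{\nu(Q')}{\nu(Q)}\cdot\frac{|Q'|}{|Q|}\Big)^{1/2}\le1,$$
where $Q'$ runs over the subcubes $l$ generations below $Q$.

Suppose that, in a given chart, there are $l$ and $\xi\in(0,1)$ with $H_l(Q)\le\xi$ for all sufficiently small $Q$. Summing over the cubes of generation $kl$ gives
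$$\sum_Q(\nu(Q)|Q|)^{1/2}\le C\xi^k.$$
The cubes of this generation with $\nu(Q)<|Q|$ have total $\nu$-mass at most $C\xi^k$. The others number at most $C\xi^k2^{kln}$. By the Borel–Cantelli lemma, $\nu$ is carried by a set of dimension at most $n-l^{-1}\log_2(1/\xi)$.

By our assumption, this cannot happen in every chart. Note that
$$2-2H_l(Q)=\sum_{Q'}\Big(\sqrt{\nu(Q')/\nu(Q)}-\sqrt{|Q'|/|Q|}\Big)^2 .$$
So in some chart there are cubes $Q_k$, with sides tending to zero, on which the rescaled and normalized measures $\nu$ converge weakly to Lebesgue measure on the unit cube.

Choose $x_k\in X$ whose rescaled positions tend to the centre of the cube. Let $r_k$ be a small fixed multiple of the side of $Q_k$. Along a subsequence, the rescaled coordinate changes converge to an invertible affine map. Hence the measures
$$\nu_k(E)=\frac{\mu(e_{x_k,r_k}(E))}{\mu(B(x_k,br_k))},\qquad E\subset\mathbb B_b,$$
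converge to normalized Lebesgue measure on $\mathbb B_b$. In particular, the pairs $(x_k,r_k)$ are eventually $2b^n$-doubling.

By Lemma 4.2(a) and (4), we may assume that $g_k=g_{x_k,r_k}$ converges to a non-constant map $g$, and that $t_k=d^{\,m(x_k,r_k)}\mu(B(x_k,br_k))$ has a positive limit. Choose a ball $Z$ such that $g$ is injective near $\overline Z$, and put $W=g(Z)$. For $\psi\in C_c(W)$ and large $k$, (Q3) and (2) give
$$\int\psi\,d\mu=t_k\int_Z\psi\circ g_k\,d\nu_k\ \longrightarrow\ c'\int_Z\psi\circ g\,dz,$$
where $c'>0$. By (Q1), $\mu|_W$ is equivalent to volume on $W$. In particular, $W\subset\mathcal J(f)$.

### Step 2. There is a conformal chart inside $\mathcal J(f)$.

By Iwaniec and Martin [IM] (see [OP1, §4] for manifolds), there is an invariant conformal structure $G$. This is a measurable Riemannian metric, uniformly comparable to the given one and with the same volume form, for which $Df$ is conformal almost everywhere.

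Call a non-constant quasiregular map from a Euclidean domain to $M$ *flat* if its derivative is almost everywhere conformal from the Euclidean metric to $G$. Flatness is preserved by postcomposition with $f$ and by precomposition with orientation-preserving Möbius maps.

Choose $x\in W$ that is a Lebesgue point of $G$ and of the density of $\mu$, with positive density. Then $(x,r)$ is $2b^n$-doubling for all small $r$. So along some sequence $r_k\to0$, the maps $g_k=g_{x,r_k}$ converge to a non-constant map $g$. Its values lie in $\mathcal J(f)$, because $W\subset\mathcal J(f)$.

After one linear change of the source variable, the conformal structures $e_{x,r_k}^*G$ converge boundedly in measure to the Euclidean structure. Choose a ball $Z$ such that $g$ is injective near $\overline Z$, and a small ball $W'\Subset g(Z)$. On $W'$, the maps $u_k=(g_k|_Z)^{-1}$ converge uniformly to $u=(g|_Z)^{-1}$.

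Write $|\cdot|_G$ for the operator norm from $G$ to the Euclidean metric. Invariance of $G$ gives $|Du_k|_G^n=(K_k\circ u_k)J_{u_k}$, where the functions $K_k$ on $Z$ are uniformly bounded and tend to 1 in measure. By weak lower semicontinuity,
$$\int_{W'}|Du|_G^n\le\liminf_k\int_{u_k(W')}K_k\le|u(\overline{W'})|=\int_{W'}J_u .$$
Pointwise, $J_u\le|Du|_G^n$, with equality only when $Du$ is conformal. Hence $u^{-1}$ is flat.

### Step 3. Linearization.

We use Liouville's theorem in the form of Gehring and Reshetnyak: for $n\ge3$, a 1-quasiconformal map of a domain is Möbius. So the transition between two injective flat maps is locally Möbius.

By Theorem 5.3, the open set $W'\subset\mathcal J(f)$ contains a point $p\in\mathrm{Rep}_q$ for some $q$. Near $u(p)$, the map $u\circ f^q\circ u^{-1}$ is Möbius, and its inverse attracts a neighbourhood uniformly to $u(p)$. It is therefore loxodromic. After changing $u$ near $p$ by a Möbius map, we may assume that $u(p)=0$ and that this map is a linear similarity $A_0$ of ratio $\lambda>1$.

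The formula $\Theta=f^{qk}\circ u^{-1}\circ A_0^{-k}$, with $k$ large on each compact set, defines a flat map $\Theta:\mathbb R^n\to M$ satisfying
$$f^q\circ\Theta=\Theta\circ A_0 .$$
Its image is an open subset of $\mathcal J(f)$, so periodic points are dense in it. Consequently **$\Theta$ has no limit at infinity**, since every periodic point in $\Theta(\mathbb R^n\setminus\{0\})$ would equal that limit.

**Claim.** *Let $\Theta_1:\mathbb R^n\to M$ be flat, and suppose $\Theta_1(z)=\Theta(w)$ with $z\notin B_{\Theta_1}$ and $w\notin B_\Theta$. Then $\Theta_1=\Theta\circ\gamma$ for an orientation-preserving similarity $\gamma$ with $\gamma(z)=w$.*

First, two flat maps on a domain that agree on a non-empty open set agree everywhere. To see this, remove both branch sets, which leaves a connected dense open set. In that set, the interior of the coincidence set is closed. Indeed, near a limit point the transition map is Möbius and is the identity on an open set.

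Now $\Theta^{-1}\circ\Theta_1$ is, near $z$, a Möbius map $\gamma$ with $\gamma(z)=w$. So $\Theta_1=\Theta\circ\gamma$ on $\mathbb R^n\setminus\{\gamma^{-1}(\infty)\}$. If $\gamma^{-1}(\infty)$ were finite, $\Theta$ would have a limit at infinity. Hence $\gamma$ is a similarity, and the Claim follows.

### Step 4. The crystallographic group.

Let $\Gamma$ be the group of orientation-preserving similarities $\gamma$ with $\Theta\circ\gamma=\Theta$. It contains no contraction, since $\Theta$ is non-constant. So it consists of isometries. It is discrete because $\Theta$ is injective on some ball. The functional equation gives $A_0\Gamma A_0^{-1}\subset\Gamma$.

The group $\Gamma$ is transitive on each fibre of $\Theta$. Indeed, let $\Theta(z)=\Theta(w)$. By (Q1), there are $z_k\to z$ and $w_k\to w$ with $\Theta(z_k)=\Theta(w_k)\notin\Theta(B_\Theta)$. The Claim gives $\gamma_k\in\Gamma$ with $\gamma_k(z_k)=w_k$. By discreteness, some $\gamma$ occurs infinitely often, and then $\gamma(z)=w$.

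By Bieberbach's structure theorem, $\Gamma$ preserves an affine subspace $E$ on which it acts cocompactly. The function $\sigma=\operatorname{dist}(\cdot,E)$ is $\Gamma$-invariant. The subgroup $A_0\Gamma A_0^{-1}$ acts cocompactly on $A_0E$, so $\sigma$ is bounded on $A_0E$. Thus $A_0E$ is parallel to $E$, and
$$\sigma(A_0z)\ge\lambda\sigma(z)-C.$$
If $E\ne\mathbb R^n$, then $\sigma(A_0^kz)\to\infty$ on a non-empty open set. Since $\sigma$ is constant on fibres of $\Theta$, the image of that open set contains no periodic point. This is a contradiction.

Hence $\Gamma$ is cocompact. The image of $\Theta$ is open and compact, so it is $M$. Therefore $\Theta$ induces a homeomorphism $\mathbb R^n/\Gamma\to M$.

Finally, apply the Claim to $\Theta_1=f\circ\Theta$, at a point outside the null set $B_{\Theta_1}\cup\Theta_1^{-1}(\Theta(B_\Theta))$. We obtain a similarity $A$ with $f\circ\Theta=\Theta\circ A$, and hence $A\Gamma A^{-1}\subset\Gamma$. Since $A^qA_0^{-1}\in\Gamma$, the ratio of $A$ is $\lambda^{1/q}>1$. So $f$ is a Lattès map.

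By Bieberbach's theorem, the translations in $\Gamma$ form a lattice of finite index. Thus $M\cong T^n/\Phi$, where $\Phi\subset SO(n)$ is the finite group of linear parts of $\Gamma$, acting affinely on the torus. ∎

## 7. Four-manifolds: proof of Corollary D

**Necessity.** Let $M$ be a closed simply connected 4-manifold with a uqr map of degree at least 2. If $b_2(M)=0$, then $M\cong S^4$ by Freedman's classification [Fr]. Otherwise, Theorem C gives $M\cong\mathbb R^4/\Gamma=T^4/\Phi$.

We use Armstrong's theorem [A]. For a properly discontinuous action on a simply connected manifold, the quotient is simply connected exactly when the group is generated by elements with fixed points. So $\Gamma$ is generated by its point stabilizers $\Gamma_z$.

Near the image of $z$, the manifold $M$ is a cone on $S^3/\Gamma_z$. Punctured 4-balls are simply connected, so $S^3/\Gamma_z$ is simply connected. By Armstrong's theorem again, $\Gamma_z$ is generated by elements with a fixed point on $S^3$. An element of $SO(4)$ fixing a line fixes a 2-plane pointwise. Hence $\Gamma$ is generated by non-trivial rotations about affine 2-planes.

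We have $H^2(M;\mathbb R)=(\Lambda^+)^\Phi\oplus(\Lambda^-)^\Phi$, where $\Lambda^\pm\cong\mathbb R^3$ are the constant self-dual and anti-self-dual 2-forms. A rotation through an angle $\alpha$ about a 2-plane acts on each of $\Lambda^\pm$ as a rotation through $\alpha$. So each summand has dimension at most 1.

If $b_2(M)=1$, then $M\cong\mathbb{CP}^2$ by [Fr], since $M$ is smooth.

If $b_2(M)=2$, choose invariant unit forms $\omega^\pm\in\Lambda^\pm$. Their sum is a non-zero invariant decomposable 2-form. So $\Phi\subset SO(2)\times SO(2)$ for some orthogonal splitting $\mathbb R^4=\mathbb R^2\times\mathbb R^2$. Each generating rotation then acts as the identity on one factor, so $\Gamma=\Gamma_1\times\Gamma_2$. Thus $M$ is a product of two simply connected closed surfaces, that is, $M\cong S^2\times S^2$.

**Existence.** The sphere $S^4$ carries non-injective uqr maps by [IM]. Let $\Gamma_0=\{z\mapsto\pm z+v:v\in\mathbb Z^2\}$, so that $\mathbb R^2/\Gamma_0\cong S^2$. The quotient of $\mathbb R^4$ by $\Gamma_0\times\Gamma_0$ is $S^2\times S^2$. Adjoining the exchange of the two factors gives the quotient $\operatorname{Sym}^2S^2\cong\mathbb{CP}^2$.

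Both quotients are piecewise Euclidean 4-manifolds. Triangulated 4-manifolds are smoothable, so both are bi-Lipschitz equivalent to smooth Riemannian manifolds. The map $z\mapsto2z$ descends to a map of degree 16. Its iterates are Lipschitz, and off a null set they are orientation-preserving local similarities of the piecewise Euclidean metric. Hence it is uqr. ∎
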